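\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Wr}{\operatorname{Wr}}

\begin{document}
\title[Moduli of curves in positive characteristic]{The moduli space of curves of large genus is of general type in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

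\begin{abstract}
We prove that, for every prime $p$, the moduli space of curves of genus $g$ in characteristic $p$ is of general type once $g$ is sufficiently large. This extends the theorem of Harris and Mumford to the range where the automorphism groups of curves are wild, and it includes $p=2$. In particular, these moduli spaces are neither rational nor separably uniruled. The main step is an extension theorem for pluricanonical forms across the wild quotient singularities. Its proof does not use resolution of singularities or a classification of automorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper determines the Kodaira dimension of the moduli space $M_g$ of curves in a fixed positive characteristic, for all large $g$. Over $\mathbb C$, the space $M_g$ is of general type for $g\ge24$ by Harris, Mumford and Eisenbud \cite{HM,EH}, and for $g=22,23$ by Farkas, Jensen and Payne \cite{FJP}. The proof has two halves. One produces many pluricanonical forms on the moduli stack $\cM_g$. The other shows, with the Reid--Tai criterion, that they stay regular on models of the coarse space.

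The first half passes to characteristic $p$ by semicontinuity. The second is a statement on tame quotient singularities. All automorphism groups are tame when $p>2g+1$, but for a given $p$ this covers only finitely many genera. Beyond that range, $p$-groups of order quadratic in $g$ act on smooth curves, and $p$-groups of exponential order act on stable curves. Their actions on deformation spaces need not be linearizable, and discrepancies cannot be read off from eigenvalues.

\subsection{The Kodaira dimension}

We call a rational pluricanonical form on a variety \emph{everywhere regular} if it is regular at every divisorial valuation of the function field. A variety is \emph{of general type} if for some $m$, its everywhere regular $m$-canonical forms define a birational map. For a smooth proper variety, this is the usual notion.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
For every prime $p$, there exists $g_0(p)$ such that $M_g$ is of general type over every algebraically closed field of characteristic $p$ whenever $g\ge g_0(p)$.
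\end{thm}

An everywhere regular form pulls back to a regular form under a separable, generically finite, dominant rational map from $Y\times\mathbb P^1$ with $Y$ smooth. Hence we obtain:

\begin{cor}
For $g\ge g_0(p)$, the space $M_g$ is not separably uniruled in characteristic $p$. In particular, it is not stably rational or separably unirational.
\end{cor}

We do not estimate $g_0(p)$, and we do not exclude inseparable unirationality.

\subsection{Extension of pluricanonical forms}

Let $\lambda$ be the Hodge class of $\cM_g$, let $\Delta$ be the boundary and let $\kappa=12\lambda-\Delta$. The canonical class of the stack is $13\lambda-2\Delta$. In Section \ref{sec:vanishing}, we construct a nonzero section $\theta_0$ of a multiple $m\kappa$ which vanishes to high order along reducible curves.

\begin{thm}[Theorem \ref{thm:extension}]\label{thm:intro-ext}
There exists an integer $M=M(p)$ with the following property. If $g\ge M$, then every $2m$-canonical form on $\cM_g$ whose divisor is at least $\operatorname{div}(\theta_0)+2mM\Delta$ is everywhere regular.
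\end{thm}

Such forms exist in abundance by the recent theorem of Bakker and Grushevsky \cite{BG} that the slope of $\cM_g$ tends to zero.

\subsection{Rational lattices along an arc}

A divisor over $M_g$ gives a discretely valued field $K$ and a curve over it, which becomes stable over a Galois extension $L$. A form can acquire a pole only if the different $\fd$ of $L/K$ exceeds the order of the Kodaira--Spencer determinant. In that case, the lattice of quadratic differentials of the stable model is within distance $3\fd$ of a lattice defined over $K$. We show that this is impossible.

We restrict $L/K$ to a generic arc. Measuring a wild quotient by Galois covers of a formal disk, and by the gap between an equivariant lattice and its invariants, is the technique of the wild McKay correspondence \cite{Yas}. Here we combine it with the multiplication of pluricanonical sections. Multiplication forces the gap to be small on most components of the curve (Section \ref{sec:mult}). A rigidity argument shows that a small gap on a component implies small ramification there (Section \ref{sec:stable}).

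The vanishing of $\theta_0$ then lets us reduce to conductors of size $O(\fd/g)$ (Section \ref{sec:large}). This alone is not enough, since $\Gal(L/K)$ may need a number of generators proportional to $g$. Section \ref{sec:small} gains the missing factor by adjoining a sparse set of generic points to a Frobenius twist of the curve.

\subsection{Related topics}

The rational Picard group of $\cM_g$ in positive characteristic was determined by Moriwaki \cite{Mor}. Sawin \cite{Saw} proved that $\overline M_{1,n}$ is not uniruled for $n\ge p\ge11$, by a cohomological method which also excludes inseparable maps. We know of no published determination of the Kodaira dimension of $M_g$ for large $g$ in a fixed positive characteristic.

Several of our tools adapt known ones. The conductor of Section \ref{sec:conductors} is an elementary form of that of Abbes and Saito \cite{AS}, and its computation on a generic arc follows an idea of Borger \cite{Bor}. The rigidity argument is of Krasner type, as in Fontaine's ramification bounds \cite{Fon}. Descent to an inseparable extension goes back to Ax \cite{Ax}. For the different as a function on a Berkovich curve, see \cite{CTT,Wae}. The construction of $\theta_0$ is a dimension count in the manner of Tai \cite{Tai}, carried out with Weil--Petersson volumes as in \cite{BG}. The inequalities it imposes are an algebraic version of Mirzakhani's bound for the Cheeger constant of a random surface \cite{Mir13}.

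\subsection{Terminology, notation and convention}

We fix an algebraically closed field $k$ of characteristic $p>0$ and assume $g\ge7$. The letter $C$ denotes positive constants which depend only on $p$ and on the parameters shown in parentheses. Valuations are real valued and denoted by $\val$, and $|a|=e^{-\val a}$.

The vertices $v$ of the dual graph $\Gamma$ of a stable curve are identified with the components. If the normalization of $v$ has genus $h$ and carries $n$ branches of nodes, we put $\chi(v)=2h-2+n$. This is the degree of $\omega$ on $v$. For a set $S$ of vertices, $\chi(S)=\sum_{v\in S}\chi(v)$, and $\partial S$ is the set of edges with exactly one end in $S$.

The normalization of $v$ has at most $C\chi(v)^4$ automorphisms preserving the set of branches. This is clear for $h\le1$, and follows from Stichtenoth's bound $O(h^4)$ for $h\ge2$ \cite{Sti}. The $p$-part of $n!$ is at most $p^n$. Therefore, if a group $H$ of automorphisms preserves $S$ and acts faithfully on the union of its components, then the $p$-part of its order satisfies
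\begin{equation}\label{eq:order}
\log_p|H|_p\le C\chi(S).
\end{equation}

\section{Differents and conductors}\label{sec:conductors}

In this section, we introduce a conductor which behaves well under base change and controls the different.

\begin{defn}
A \emph{divisorial field} $E$ is the fraction field of the strict henselization $O_E$ of a smooth $k$-variety at a point of codimension one. An \emph{arc field} is a field $k'(\!(t)\!)$ with $k'\supset k$ algebraically closed. We write $k_E$ for the residue field and $\varpi=\varpi_E$ for the value of a uniformizer $t$. Extensions are always compatible with valuations, so that $\varpi$ need not be $1$.
\end{defn}

For a divisorial field, we put $\Omega_E=\Omega_{O_E/k}$ and choose coordinates $x_1,\dots,x_n=t$ whose differentials form a basis. For an arc field, $\Omega_E=O_E\,dt$ and $t$ is the only coordinate. For a finite separable extension $E'/E$, the \emph{different} $\fd(E'/E)$ is the sum of the values of the elementary divisors of $\Omega_E\otimes O_{E'}\to\Omega_{E'}$. It is additive in towers.

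The substitution $x_i\mapsto x_i+\epsilon_i$ defines the Taylor expansion $\tau\colon O_E\to O_E[[\epsilon_1,\dots,\epsilon_n]]$. It extends uniquely to $E'\to E'[[\epsilon_1,\dots,\epsilon_n]]$.

\begin{defn}
If $E'\neq E$, the \emph{conductor} $\fc(E'/E)$ is the infimum of the numbers $c\ge\varpi_E$ such that $\tau(a)$ converges on the open polydisk of radius $e^{-c}$ for all $a\in E'$. We put $\fc(E/E)=0$.
\end{defn}

The expansions of elements of $E$ converge on these polydisks. So it suffices to test generators of $E'$, and the conductor is finite by the implicit function theorem.

Given a divisorial field $E$, let $k'$ be an algebraic closure of $k_E(\xi_1,\dots,\xi_{n-1})$, where the $\xi_i$ are variables. There is a unique local homomorphism $O_E\to k'[[t]]$ which induces the inclusion of residue fields, with $t\mapsto t$ and $x_i\mapsto\bar x_i+\xi_it$ for $i<n$. We call $F=k'(\!(t)\!)$ the \emph{generic arc} of $E$.

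\begin{lem}\label{lem:cond}
Let $E'/E$ be a finite separable extension.
\begin{enumerate}
\item The conductor of a compositum is the maximum of the conductors. For every extension $E_1/E$ of divisorial or arc fields, $\fc(E'E_1/E_1)\le\fc(E'/E)$.
\item A derivation $\partial$ of $O_E$ satisfies $\val(\partial a)\ge-\fc(E'/E)$ for $a\in O_{E'}$. Moreover,
\[
\fd(E'/E)\le(1+\log_p[E':E]_p)\,\fc(E'/E).
\]
For arc fields, $\fd(E'/E)\le\fc(E'/E)$.
\item If $F$ is the generic arc of $E$, then $\fc(E'F/F)=\fc(E'/E)$.
\item Let $F'/F$ be a Galois extension of arc fields whose upper ramification group $G^u$ is trivial for some $u\ge0$. Then $\fc(F'/F)\le(u+1)\varpi_F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We test on generators. The expansions over $E_1$ of the coordinates of $E$ have integral coefficients, so they map each polydisk into the one of the same radius.

(2) If $a\in O_{E'}$, then $\tau(a)$ is integral over $\tau(O_E)$, hence bounded by $1$ on the polydisk. This gives the first assertion, and bounds the value of each elementary divisor by $\fc(E'/E)$. The residue extension is purely inseparable. Thus $O_{E'}$ is generated over $O_E$ by a uniformizer and at most $\log_p[E':E]_p$ further elements, which bounds the number of nontrivial elementary divisors.

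(3) The expansion of $a\in E'$ over $F$ is $\tau(a)(\xi_1\epsilon,\dots,\xi_{n-1}\epsilon,\epsilon)$. The $\xi_i$ are algebraically independent over $k_{E'}$. Hence the coefficient of $\epsilon^j$ has the same norm as the largest coefficient of degree $j$ in $\tau(a)$. If $E'\subset F$, this shows $\fd(E'/E)=0$, so $E'=E$.

(4) Write $F'=k'(\!(\pi)\!)$ and $t=t(\pi)$. For $r\le1$, let $|\cdot|_r$ be the Gauss norm in $z-1$ of radius $r$. The Weierstrass preparation theorem gives
\[
|t(z\pi)-t|_r=\prod_{\sigma\in G}\max(r|\pi|,|\sigma\pi-\pi|).
\]
By the definition of the upper numbering \cite[Ch.~IV]{Ser},
\begin{equation}\label{eq:herbrand}
G^u=\{\sigma\mid|\sigma\pi/\pi-1|\le r\}\quad\text{if}\quad|t(z\pi)-t|_r=e^{-(u+1)\varpi_F}.
\end{equation}
If this group is trivial, then $z\mapsto t(z\pi)-t$ is invertible on the open disk of radius $r$. Its inverse gives the expansion of $\pi$.
\end{proof}

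\section{Lattices over an arc}

In this section, we prove a descent lemma for lattices. We fix a Galois extension $F'/F$ of arc fields with group $G$, and an $F$-vector space $V$ of finite dimension.

A \emph{lattice} is a finitely generated $O_{\overline F}$-submodule which spans $V\otimes\overline F$. It is \emph{rational} if it is generated by elements of $V$. It is a \emph{$G$-lattice} if it is generated by a $G$-stable subset of $V\otimes F'$. We write $\Lambda(\nu)$ for $a^{-1}\Lambda$, where $\val a=\nu$. Two lattices have proportional bases, and the values of the ratios are their \emph{exponents}. Their \emph{distance} $\dist(\Lambda,N)$ is the sum of the absolute values of the exponents.

\begin{defn}
For a finitely generated submodule $\Lambda$ and a lattice $N$, we write $\Lambda\prec_{\nu,n}N$ if $\Lambda\subset N(\nu)+U$ for a subspace $U$ of dimension at most $n$.
\end{defn}

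By the theory of elementary divisors, this holds if and only if a direct summand of $\Lambda$ of corank at most $n$ lies in $N(\nu)$. The relation is transitive if we add the indices. For lattices, it is reversed by duality, and $\dist(\Lambda,N)\le n\nu$ implies $\Lambda\prec_{\nu,n}N$.

\begin{lem}\label{lem:descent}
Let $q$ be a power of $p$, and let $\nu,\mu\in(\varpi_F/q)\mathbb Z$ with $\fd(F'/F)\le q\nu$. Let $\Lambda$ be a $G$-lattice and $N$ a rational lattice.
\begin{enumerate}
\item If $\Lambda\prec_{\mu,n}N$, then there is a rational lattice $N'\supset N$ with $N'\prec_{0,qn}N$ and $\Lambda\subset N'(\mu+\nu)$.
\item If $N\prec_{\mu,n}\Lambda$, then there is a rational lattice $N'\subset N$ with $N\prec_{0,qn}N'$ and $N'\subset\Lambda(\mu+\nu)$.
\end{enumerate}
\end{lem}

\begin{proof}
The second assertion is dual to the first. Put $F_1=F^{1/q}$. The extension $F'F_1=F'^{1/q}$ of $F_1$ has group $G$ and different at most $\nu$. Let $\Lambda_1\subset\Lambda$ be generated by the elements of $\Lambda$ in $V\otimes F_1$. Take an integral basis $a_i$ of $F'F_1/F_1$ with trace-dual basis $a_i^*$. The identity $s=\sum a_i^*\operatorname{Tr}(a_is)$ shows that $\Lambda\subset\Lambda_1(\nu)$.

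Now $\Lambda_1\prec_{\mu,n}N$, and both lattices are defined over $F_1$. Hence $\Lambda_1(-\mu)$ lies in the span of $N$ and at most $n$ vectors of $V\otimes F_1$. Each of these has $q$ components with respect to the basis $t^{i/q}$ of $O_{F_1}$ over $O_F$. We obtain $N'$ by adding all these components to $N$.
\end{proof}

\section{Stable curves and rigidity}\label{sec:stable}

In this section, we bound the ramification of a component in terms of rational lattices. Until the end of Section \ref{sec:small}, we work in the following setting.

\begin{assumption}\label{assu}
Let $X$ be a smooth projective curve of genus $g$ over a divisorial field $E$. Let $L/E$ be a finite Galois extension with group $G$, over which $X$ has a stable model $\cX$. We suppose that $G$ acts faithfully on the special fiber.
\end{assumption}

This assumption is preserved when we replace $E$ by a divisorial extension $E_1$ and $L$ by $LE_1$.

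We give an edge $e$ of $\Gamma$ the length $w_e=\val q_e$, where $xy=q_e$ is the equation of the node. Let $G_v$ be the subgroup which fixes the component $v$ pointwise. We put $\fc_v=\fc(L^{G_v}/E)$. From Lemma \ref{lem:cond}, $\fc(L/E)=\max_v\fc_v$.

Let $F$ be the generic arc of $E$ and let $F'=LF$. The stable model defines $\Gal(F'/F)$-lattices
\[
\Lambda_m=H^0(\cX,\omega^m)\otimes O_{\overline F}\quad\text{in}\quad V_m=H^0(X_F,\omega^m).
\]
It also defines a norm $\|\cdot\|_x$ on pluricanonical forms at each point $x$ of the geometric Berkovich curve. This curve contains $\Gamma$ as its skeleton. For a lattice $N$ in $V_4$, we put
\[
f_N(x)=\max_{s\in N}\log\|s\|_x.
\]
For a function $h$, we write $|dh(e)|$ for the absolute difference of its values at the ends of $e$.

\begin{lem}\label{lem:energy}
Let $h=\max(f_N-b,0)$ with $b\in\mathbb R$. On $\Gamma$, and on every subdivision of $\Gamma$ with $\chi=0$ at the new vertices, we have
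\[
\sum_e\frac{|dh(e)|^2}{w_e}\le4\sum_v\chi(v)h(v).
\]
\end{lem}

\begin{proof}
For a nonzero section $s$ of $\omega^4$, the function $\log\|s\|$ is convex on each edge. Its outgoing slopes at $v$ are the negatives of the orders, at the branches, of its normalized reduction on $v$. Their sum is at least $-4\chi(v)$. We choose $s\in N$ of maximal norm at $v$ and obtain
\[
\sum_{e=vv'}\frac{f_N(v)-f_N(v')}{w_e}\le4\chi(v).
\]
Multiply this by $h(v)$ and sum over $v$. The lemma follows, since $h$ is a nondecreasing $1$-Lipschitz function of $f_N$.
\end{proof}

\begin{prop}\label{prop:rigid}
Let $N$ be a rational lattice in $V_4$, let $v$ be a vertex and let $\mu\ge0$. If $\Lambda_4\subset N(\mu)$ and $f_N(v)\le\mu$, then $\fc_v\le18\mu$.
\end{prop}

\begin{proof}
\emph{Relations.} On a stable curve, $\omega^2$ is globally generated and $\omega^4$ is very ample \cite{CFHR}. The base point free pencil trick gives $\Lambda_2\Lambda_m=\Lambda_{m+2}$ for $m\ge4$. Hence $\Lambda_4^d=\Lambda_{4d}$ for all $d\ge1$. Since $H^1(\omega^4)=0$, the ideal of the special fiber is $3$-regular. So it is generated by reductions of relations of degree at most $3$ among a basis $s_0,\dots,s_l$ of $H^0(\cX,\omega^4)$.

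The Wronskian $\Wr(a,b)=b^2d(a/b)$ of two sections of $\omega^4$ is a section of $\omega^9$, and $\|\Wr(a,b)\|_v\le\|a\|_v\|b\|_v$. We therefore also have relations
\begin{equation}\label{eq:wr}
\Wr(s_i,s_j)^4=P_{ij}(s_0,\dots,s_l),
\end{equation}
where $P_{ij}$ is a form of degree $9$ with integral coefficients.

\emph{Transport.} Write $F'=k'(\!(\pi)\!)$. Take a basis $n_j\in V_4$ of $N$ and write $s_i=\sum_j\lambda_{ij}(\pi)n_j$, so that $|\lambda_{ij}|\le e^\mu$. For $|z|=1$, we put
\[
s_i(z)=\sum_j\lambda_{ij}(z\pi)n_j.
\]
Then $s_i(1)=s_i$ and $s_i(\sigma\pi/\pi)=\sigma(s_i)$. Let $\|\cdot\|_r$ combine $\|\cdot\|_v$ with the Gauss norm $|\cdot|_r$. It is continuous in $r\in(0,1]$. Fix $r_1\le1$ with $|t(z\pi)-t|_{r_1}<e^{-18\mu}$.

We claim that for $r\le r_1$, the $s_i(z)$ satisfy the above relations up to errors of norm less than $1$. Expanding a relation multilinearly in the $n_j$, we write it as $\sum_J\gamma_Jm_J=0$. Here $\gamma_J\in F'$, the $m_J$ are $F$-rational sections, and $|\gamma_J|,\|m_J\|_v\le e^{9\mu}$. The linear relations among the $m_J$ with coefficients in $O_F$ form a direct summand. Let $(b_{aJ})_J$ be a basis of it. Then $\gamma_J=\sum_a\beta_ab_{aJ}$ with $|\beta_a|\le e^{9\mu}$, and
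\[
\sum_J\gamma_J(z\pi)m_J=\sum_{a,J}\beta_a(z\pi)\bigl(b_{aJ}(t(z\pi))-b_{aJ}(t)\bigr)m_J
\]
has norm at most $e^{18\mu}|t(z\pi)-t|_r<1$. The left side is the relation evaluated at the $s_i(z)$, with $\pi$ replaced by $z\pi$ in its coefficients. This replacement does not change the reductions of the coefficients. The claim follows whenever the $s_i(z)$ have norm at most $1$, which is the only case we use.

\emph{Constancy.} We show that $\max_i\|s_i(z)-s_i\|_{r_1}<1$. The corresponding norm tends to $0$ with $r$. So if the assertion fails, it equals $1$ at some smallest $r\le r_1$, and $r\in|\overline F^\times|$.

Let $Y$ be the normalization of $v$. Reducing at this radius, we get sections $\bar s_i(u)$ on $Y$, regular away from the branches. They depend algebraically on a parameter $u$, which lies in $\mathbb A^1$ if $r<1$ and in $\mathbb G_m$ if $r=1$. They equal $\bar s_i$ at one value $u_0$, and are not all independent of $u$.

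By the claim, they define a rational map $\phi_u\colon Y\dashrightarrow Y$ over $k'(u)$, which specializes to the identity at $u_0$ at the generic point of $Y$. Thus $\bar s_i(u)=c\,\phi_u^*\bar s_i$ for a nonzero function $c$. Some $\Wr(\bar s_i,\bar s_j)$ is nonzero on $Y$, so \eqref{eq:wr} gives $c^8=c^9$. Hence $c=1$.

If $Y$ has positive genus, then $\phi_u$ is independent of $u$, because the parameter curve is rational. Otherwise choose a coordinate $x$ such that $0,1,\infty$ are branches. At each branch, some $\bar s_i$ has a pole of order exactly $4$. Its pullback is regular away from the branches. Therefore, if $\phi_u$ sends a point which is not a branch to a branch, the ramification index is divisible by $p$. It follows that $\dlog\phi_u$ has poles only at branches, with residues in $\mathbb F_p$. So it is independent of $u$ and equals $\dlog x$. Likewise $\dlog(\phi_u-1)=\dlog(x-1)$. Dividing these two equalities, we get $\phi_u=x$.

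In both cases $\bar s_i(u)=\bar s_i$, a contradiction.

\emph{Conclusion.} If $|\sigma\pi/\pi-1|\le r_1$, we have shown that $\sigma(s_i)$ and $s_i$ have the same reduction on $v$. Thus $\sigma\in G_v$. By \eqref{eq:herbrand}, the group $\Gal(F'/F)^u$ lies in $G_v$ whenever $u\ge0$ and $(u+1)\varpi>18\mu$. If $18\mu<\varpi$, we take $u=0$ and get $L^{G_v}\subset F$. Otherwise we apply Lemma \ref{lem:cond} (4) to the fixed field of this group. Lemma \ref{lem:cond} (3) finishes the proof.
\end{proof}

\section{Multiplication of sections}\label{sec:mult}

In this section, we verify the hypothesis of Proposition \ref{prop:rigid} on most components, starting from information on $\Lambda_2$ alone.

\begin{prop}\label{prop:bulk}
Suppose that $\fc:=\fc(L/E)>0$, that $\sum w_e\le B$, and that $\dist(\Lambda_2,N)\le B$ for a rational lattice $N$. Let $q$ be a power of $p$ and put $\mu=24\fc/q$. Then there are a rational lattice $N_*$ in $V_4$ and a set $S_*$ of vertices such that
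\[
\Lambda_4\subset N_*(\mu),\qquad f_{N_*}(v)\le\mu\ \ (v\notin S_*),\qquad\chi(S_*)\le Cq^3B/\fc.
\]
\end{prop}

\begin{proof}
Bicanonical sections do not generate on elliptic tails, so we first pass to the pseudo-stable model of Schubert \cite{Sch}. An elliptic tail is a subcurve of arithmetic genus one which meets the rest in one node. Let $\cX^\flat$ be the normal model over $O_{F'}$ obtained by contracting these tails \cite[\S6.7]{BLR}. Its special fiber is reduced. Each contraction preserves the arithmetic genus and creates a unibranch point, which is therefore an ordinary cusp. So the special fiber satisfies the hypotheses of Lemma \ref{lem:mult}.

Comparing degrees on the tails, we see that the dualizing sheaf of $\cX^\flat$ pulls back to $\omega(\sum D_e)$. Here $D_e$ is the Cartier divisor supported on the tail with node $e$ and generically defined by $q_e$. Let $\Lambda_m^\flat\supset\Lambda_m$ be the resulting lattices. The divisor $D_e$ is flat over $O_{F'}/q_e$, and $\omega^m(jD_e)$ has degree $m-j$ on the tail. Hence $\dist(\Lambda_m^\flat,\Lambda_m)\le m^2B$. Lemma \ref{lem:mult} also gives $\Lambda_4^\flat=(\Lambda_2^\flat)^2$.

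Choose $\nu\in(\varpi/q)\mathbb Z$ with $\fc/q\le\nu\le2\fc/q$, and put $n=16B/\nu$. Since $\fd(F'/F)\le\fc$, we may use Lemma \ref{lem:descent}. We have
\[
N\prec_{\nu,n}\Lambda_2^\flat\prec_{\nu,n}N,\qquad\Lambda_4^\flat\prec_{\nu,n}\Lambda_4.
\]
Part (2) of that lemma gives a rational lattice $N_2$ with
\[
N_2\subset\Lambda_2^\flat(2\nu),\qquad\Lambda_2^\flat\prec_{\nu,2qn}N_2.
\]
A direct summand of $\Lambda_2^\flat$ of corank at most $2qn$ lies in $N_2(\nu)$. We apply Lemma \ref{lem:mult} to its reduction and use Nakayama's lemma. This gives $\Lambda_4^\flat\prec_{2\nu,Cqn}N_2^2$. Part (1) of Lemma \ref{lem:descent} now gives a rational lattice $N_4$ with $\Lambda_4^\flat\subset N_4(3\nu)$ and $N_4\prec_{0,Cq^2n}N_2^2$. As $N_2^2\subset\Lambda_4^\flat(4\nu)$, we obtain
\[
N_4\prec_{5\nu,Cq^2n}\Lambda_4.
\]

Let $H=\{s\in V_2\otimes\overline F\mid sN_2\subset N_4\}$. This is a rational lattice, and it contains $\Lambda_2^\flat(-5\nu)$. Since the residue field is infinite, some $s\in H$ has maximal norm at every vertex. We have $s\Lambda_2\prec_{6\nu,Cq^2n}\Lambda_4$. Thus $sW\subset\Lambda_4(6\nu)$ for a direct summand $W$ of $\Lambda_2$ of corank at most $Cq^2n$.

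Let $S_*$ be the set of components on which the reduction of $W$ vanishes. Lemma \ref{lem:subcurve} gives $\chi(S_*)\le Cq^2n\le Cq^3B/\fc$. For $v\notin S_*$, some element of $W$ has norm $1$ at $v$, so $\|s\|_v\le e^{6\nu}$. Finally $\Lambda_4\subset(\Lambda_2^\flat)^2\subset H^2(10\nu)$, and we can take $N_*=H^2$.
\end{proof}

\section{Sections vanishing along reducible curves}\label{sec:vanishing}

In this section, we construct the section $\theta_0$. We fix a small absolute constant $\epsilon_0>0$, which is determined in the proof below.

\begin{defn}
Nonnegative weights $\beta_e$ on the edges of $\Gamma$ are \emph{admissible} if every nonempty connected set $S$ of vertices with $\chi(S)\le\epsilon_0g$ satisfies
\begin{equation}\label{eq:cut}
\sum_{e\in\partial S}\sqrt{\beta_e}\ge\frac{\chi(S)}{8\pi}\log\frac g{\chi(S)}.
\end{equation}
\end{defn}

\begin{prop}\label{prop:theta}
For large $g$, there are $m>0$ and a nonzero section $\theta_0$ of $m\kappa$ on $\cM_g$ over $k$ with the following property. For every stable curve over a discrete valuation ring over $k$ with smooth generic fiber, there are admissible weights $\beta$ such that $\val\theta_0\ge m\sum_e\beta_ew_e$.
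\end{prop}

\begin{proof}
Consider a stable graph consisting of a vertex with $\chi\le\epsilon_0g$, joined by $l\ge1$ edges to some other vertices, with no further edges. We have $l\le\chi+2$. The corresponding product $\mathcal N$ of moduli stacks has an unramified gluing map to $\cM_g$. Along it, consider the ideal generated by the monomials $q_1^{b_1}\cdots q_l^{b_l}$ in the node parameters such that $b/m$ satisfies \eqref{eq:cut}.

We look for $\theta_0$ in all these ideals. Locally, their intersection is generated by monomials $q^b$ with $b/m$ admissible, so such a section has the required property. The quotients by these ideals are flat over $\mathbb Z$. It therefore suffices to find a section in characteristic zero, make it primitive over $\mathbb Z_{(p)}$, and reduce it.

For one graph, the number of linear conditions is at most
\[
\sum_bh^0\Bigl(\mathcal N,\,m\kappa+\sum_ib_i(\psi_i+\psi_i')\Bigr),
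\]
where $b/m$ violates \eqref{eq:cut}, and $\psi_i,\psi_i'$ are the cotangent classes at the $i$-th node. The class $\kappa$ is ample and the cotangent classes are nef. So Fujita vanishing and Riemann--Roch evaluate this sum as $m\to\infty$.

Let $V_{h,n}(\ell)$ be the Weil--Petersson volume polynomials, and put $V_{h,n}=V_{h,n}(0)$. By \cite{Mir07}, they are the volumes of the classes $2\pi^2\kappa+\sum\ell_i^2\psi_i/2$. We substitute $\ell_i=2\pi\sqrt{b_i/m}$. After division by $h^0(\cM_g,m\kappa)$, the sum is asymptotically at most
\begin{equation}\label{eq:integral}
\frac{C^\chi}{V_{g,0}}\int_{\sum\ell_i\le R}\ \prod_vV_{h_v,n_v}(\ell)\prod_i\ell_i\,d\ell_i,\qquad R=\frac\chi4\log\frac g\chi.
\end{equation}
Here $C$ is absolute, and accounts for generic stabilizers.

We use three estimates. The first two are in \cite[\S3]{Mir13} and \cite[\S3]{MZ}, and the third is \cite[Theorem 1.2]{MZ}:
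\begin{gather*}
V_{h,n}(\ell)\le e^{\sum\ell_i/2}V_{h,n},\qquad V_{h-1,n+4}\le V_{h,n+2},\\
V_{h,n}\asymp a(2h-2+n)\ \text{ for fixed }n,\qquad\text{where }a(j)=(4\pi^2)^j(j-1)!/\sqrt j.
\end{gather*}
The last two imply $V_{h,n}\le Ca(2h-2+n)$ for all $h$ and $n$. The first bounds the integral in \eqref{eq:integral} by $e^RR^{2l}/(2l)!\le(g/\chi)^{\chi/2}$ times the product of the $V_{h_v,n_v}$.

For a given $\chi$, there are at most $C^\chi$ choices of the numbers of edges at all the vertices. We sum over the genera using $\sum_{i+i'=j}a(i)a(i')\le Ca(j)$. We also have $a(\chi)a(2g-2-\chi)\le2(\chi/g)^\chi a(2g-2)$. So the sum of \eqref{eq:integral} over all graphs is at most
\[
\sum_{1\le\chi\le\epsilon_0g}(C\chi/g)^{\chi/2}.
\]
If $C\epsilon_0\le1/4$, this tends to zero as $g\to\infty$. Hence $\theta_0$ exists for large $m$.
\end{proof}

\section{Large conductors}\label{sec:large}

In this section, we remove the conductors which are much larger than $B/g$, at a small cost in the different. In addition to Assumption \ref{assu}, we make the following one.

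\begin{assumption}\label{assu:B}
We have $\sum w_e\le B$, and $\sum\beta_ew_e\le B$ for some admissible weights $\beta$. Moreover $\Lambda_2$ is at distance at most $B$ from a lattice generated by elements of $H^0(X,\omega^2)$.
\end{assumption}

This is also preserved by extensions of $E$.

\begin{prop}\label{prop:scale}
There is a constant $A_0=A_0(p)$ with the following property. Let $\fc=\fc(L/E)$, $\rho=g\fc/B$ and $S=\{v\mid\fc_v>\fc/2\}$. If $\rho\ge A_0$, then $S$ is nonempty and
\[
\chi(S)\,\fc\le CB/(\log\rho)^2.
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:bulk} with the smallest power $q\ge1728$ of $p$, so that $\mu\le\fc/72$. Let $h=\max(f_{N_*}-\mu,0)$ and $I=\sum\chi(v)h(v)$. For $v\in S$, Proposition \ref{prop:rigid} gives $f_{N_*}(v)>\fc/36$. Hence $\chi(S)\fc\le72I$.

The function $h$ is supported on $S_*$, and $\chi(S_*)\le Cg/\rho$. If $A_0$ is large, we can apply \eqref{eq:cut} to the connected components of each set $\{h>y\}$ with $y>0$, and the logarithm there is at least $\frac12\log\rho$. We integrate over $y$ and use the Cauchy--Schwarz inequality and Lemma \ref{lem:energy}:
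\[
\frac{\log\rho}{16\pi}\,I\le\sum_e\sqrt{\beta_e}\,|dh(e)|\le\Bigl(\sum_e\beta_ew_e\Bigr)^{1/2}(4I)^{1/2}.
\]
Thus $I\le CB/(\log\rho)^2$.
\end{proof}

\begin{cor}\label{cor:large}
For $A\ge A_0$, there is an intermediate field $E'$ of $L/E$ with
\[
\fc(L/E')\le AB/g,\qquad\fd(E'/E)\le CB/\log A.
\]
\end{cor}

\begin{proof}
Suppose $\rho>A$. The set $S$ is $G$-stable. Let $E_1$ be the compositum of the $L^{G_v}$ for $v\in S$. From \eqref{eq:order} and Lemma \ref{lem:cond}, we have $\fd(E_1/E)\le C\chi(S)\fc$ and $\fc(L/E_1)\le\fc/2$. We replace $E$ by $E_1$ and repeat until $\rho\le A$. Since $\rho$ is at least halved at each step, the differents add up to at most $CB\sum_{i\ge0}(\log2^iA)^{-2}$.
\end{proof}

\section{Small conductors}\label{sec:small}

In this section, we show that conductors of size $O(B/g)$ contribute little to the different, provided that the edges are short. We keep Assumption \ref{assu}.

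\subsection{Divisorial points}

The Berkovich curve $X^{\mathrm{an}}$ over the completion of $E$ contains $\Gamma/G$. Let $x\in\Gamma$ be a point whose image is divisorial. Let $O_x\subset E(X)$ be its valuation ring and $k(x)$ the residue field. The relative dualizing module of $O_x$ is $\det\Omega_{O_x/k}\otimes(\det\Omega_E)^{-1}$. Its generators are rational $1$-forms on $X$.

\begin{defn}
We define $\delta(x)=\log\|\eta\|_x$ for such a generator $\eta$. We also put
\[
\iota(x)=-\max_{\varphi\in O_x}\log\|d\varphi\|_x\ge0,\qquad d(x)=\dim\Omega_{k(x)/k_E}.
\]
\end{defn}

The Frobenius twist $X^{(j)}$ of $X$ over $E$ also satisfies Assumption \ref{assu}. It has the same group, the same subgroups $G_v$ and the same graph, with lengths $p^jw_e$. We denote its invariants by $\delta_j$ and $\iota_j$.

We will use that the dualizing module of a normalization is contained in that of the original ring.

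\begin{lem}\label{lem:delta}
We have
\[
0\le\delta(x)\le d(x)\bigl(\fc(L/E)+\varpi\bigr),\qquad\delta_j(x)=\delta_{j+1}(x)+(p-1)\iota_j(x).
\]
\end{lem}

\begin{proof}
Over a finite extension of $E$, the point $x$ is a component of a semistable model, and then $\delta(x)=0$. Base change followed by normalization does not increase $\delta$. Hence $\delta(x)\ge0$.

Let $T$ be the torsion submodule of $\Omega_{O_x/O_E}$. A generator of $\Omega_{O_x/O_E}/T$ has norm at most $1$. So $\delta(x)$ is at most the sum of the values of the elementary divisors of $\Omega_E\otimes O_x\to\Omega_{O_x/k}$. The module $\Omega_{O_x/O_E}$ has rank one and at most $d(x)+1$ generators, so at most $d(x)$ of these are nontrivial.

By Lemma \ref{lem:cond}, a derivation $\partial$ of $O_E$ satisfies $|\partial a|\le e^{\fc(L/E)+\varpi}|a|$ on $L$. Choose an \'etale local coordinate $\xi$ of $\cX$ on the component or at the node where $x$ is centered. The valuation $x$ is monomial on $L(\xi)$, and is unramified over it. Extending $\partial$ by $\partial\xi=0$ therefore preserves the inequality. This bounds each elementary divisor by $\fc(L/E)+\varpi$.

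For the formula, we may assume $j=0$. The function field of $X^{(1)}$ is $E\cdot E(X)^p$. Let $O'$ be its intersection with $O_x$. The extension $O_x/O'$ is finite of degree $p$, so $O_x=O'[\varphi]$ with $\varphi^p\in O'$. It follows that $\|d\varphi\|_x=e^{-\iota(x)}$. By adjunction, a generator $\eta'$ for $O'$ gives the generator $(\eta'/d(\varphi^p))\,d\varphi$ for $O_x$. Here $d(\varphi^p)$ is taken on $X^{(1)}$, where its norm is $\|d\varphi\|_x^p$. Taking norms gives the formula.
\end{proof}

\begin{lem}\label{lem:sigma}
There is a finite set $\Sigma$ of divisorial points of $X^{\mathrm{an}}$ such that
\[
\sum_{x\in\Sigma}p^{d(x)-1}\le2g-2,
\]
and $\Sigma$ meets every loop and contains every point whose residue curve is not geometrically rational.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of components of the minimal regular model on which $\omega$ has positive degree. These degrees add up to at most $2g-2$, and each is a multiple of the geometric multiplicity of the component. From
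\[
[k(x):k(x)^p]=p[k_E:k_E^p],\qquad[k(x):k_Ek(x)^p]=p^{d(x)},
\]
we see that $k_E\otimes_{k_E^p}k(x)^p$ has length $p^{d(x)-1}$. So the geometric multiplicity is at least this number.

The space $X^{\mathrm{an}}$ is the inverse limit of the dual graphs of regular models with simple normal crossings. Blowing up a closed point subdivides an edge or attaches a leaf, and the new curve is rational. So all loops and all nonrational points lie on any one of these graphs. On such a model, a connected union $Z$ of components outside $\Sigma$ contracts to a regular point or a rational singularity of the canonical model \cite[\S27]{Lip}. Thus $H^1(\cO_Z)=0$, and $Z$ is a tree of geometrically rational curves.
\end{proof}

\subsection{Generic points}

Let $x_1,\dots,x_n$ be distinct points of $\Gamma$ as above. Over $\overline E$, they define a product Gauss valuation on the function field of $X^n$. Its restriction to $E(X^n)$ gives, after strict henselization, a divisorial field $E^+$. Put $L^+=LE^+$. We work over the generic arc $F$ of $E^+$, and let $N$ be the smallest rational lattice containing $\Lambda_4$.

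\begin{lem}\label{lem:points}
We have
\[
\fd(L/E)\le\fd(L^+/E^+)+\sum_i\delta(x_i),\qquad0\le f_N\le\fc(L/E).
\]
Moreover there are integers $z_i\ge0$ with $\sum z_i\le8g$ and
\[
f_N(x_i)\le\varpi+z_i(\iota(x_i)+\varpi).
\]
\end{lem}

\begin{proof}
Let $\delta^+_E$ and $\delta^+_L$ be the logarithmic norms of generators of the dualizing modules of $O_{E^+}/O_E$ and $O_{L^+}/O_L$. Comparing determinants of differentials gives
\[
\fd(L/E)-\fd(L^+/E^+)=\delta_E^+-\delta_L^+.
\]
As in Lemma \ref{lem:delta}, we have $\delta^+_L\ge0$. The ring $O_{E^+}$ is a strict localization of the normalization of $\bigotimes O_{x_i}$, so $\delta^+_E\le\sum\delta(x_i)$.

Put $F'=L^+F$, with uniformizer $\pi$. The lattice $N$ is generated by the components of the elements of $H^0(\cX,\omega^4)$ in the basis $1,\pi,\pi^2,\dots$ of $O_{F'}$ over $O_F$. Expressing components as traces shows $N\subset\Lambda_4(\fd(F'/F))$. This gives the bounds on $f_N$.

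The tautological point $y_i\in X(F)$ lies in an open residue disk $D_i$ at $x_i$, which contains no $\overline E$-point. Let $z$ be a coordinate identifying $D_i$ with the open unit disk, with $z(y_i)=0$. Choose $\varphi\in O_{x_i}$ with $\|d\varphi\|_{x_i}=e^{-\iota}$, where $\iota=\iota(x_i)$. Neither $\varphi$ nor $d\varphi$ has zeros or poles in $D_i$. Hence $\varphi-\varphi(y_i)=\sum a_jz^j$ with $|a_j|\le1$ and $|a_1|=e^{-\iota}$. So $\varphi$ is a coordinate on $|z|<e^{-\iota}$.

Choose $\gamma\in F$ with $e^{-2\iota-\varpi}\le|\gamma|<e^{-2\iota}$. The function $\psi=(\varphi-\varphi(y_i))/\gamma$ is an $F$-rational coordinate on a closed disk of radius at least $e^{-\iota-\varpi}$. Let $x_i'$ be its Gauss point. On this disk, a section over $F'$ has the form $\sum b_j\psi^j(d\varphi)^4$ with $b_j\in F'$. Its components are obtained by taking components of the $b_j$, which increases absolute values by a factor at most $e^\varpi$. Hence $f_N(x_i')\le\varpi$.

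Choose $s\in N$ of maximal norm at all the $x_i$, and let $z_i$ be its number of zeros in $D_i$. Then $\sum z_i\le8g-8$. Between $x_i'$ and $x_i$, the slope of $\log\|s\|$ is at most $z_i$. The last inequality follows.
\end{proof}

\subsection{The estimate}

\begin{prop}\label{prop:small}
For $A\ge1$ and $\epsilon>0$, there is an integer $M=M(p,A,\epsilon)$ with the following property. Suppose that $G$ is a $p$-group, that $g\ge M$, and that for some $B>0$,
\[
\fc(L/E)\le AB/g,\qquad\sum w_e\le B/M,\qquad\varpi\le B/g^3.
\]
Then $\fd(L/E)\le\epsilon B$.
\end{prop}

\begin{proof}
We rescale the valuation so that $B=g$. It suffices to prove $\fd(L/E)\le C\epsilon g$. We will choose large integers $K_0,K_1,T,K_2,J$ in this order, and $M$ last. A term $o(g)$ is one whose ratio to $g$ tends to zero as $M\to\infty$.

By Lemma \ref{lem:cond}, passing to the fixed field of a subgroup of index $p^n$ lowers the different by at most $(n+1)A$. We call the amount by which it is lowered the \emph{cost}. Conductors do not increase.

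\emph{Step 1: bounded orbits.} Suppose that an orbit of half-edges has more than $K_0$ elements. A maximal subgroup containing a stabilizer has index $p$, and splits this orbit into $p$ orbits. We pass to this subgroup. The sum of $\min(1/|Gh|,p/K_0)$ over all half-edges $h$ increases by at least $1$. As there are fewer than $6g$ half-edges, this process stops after at most $6pg/K_0$ steps.

Next we pass to the subgroup which fixes pointwise every component with $\chi(v)>K_0$. Each such component multiplies the index by at most $CK_0\chi(v)^4$. Let $G_1$ be the resulting group. The cost so far is at most $CAg(\log K_0)/K_0+A$. We choose $K_0$ so that this is at most $\epsilon g+o(g)$.

\emph{Step 2: pieces.} We call a vertex \emph{moved} if $G_1$ does not fix its component pointwise. We call an edge \emph{moved} if $G_1$ does not fix its half-edges. The moved vertices and edges form a subgraph $\Gamma'$ of degree at most $K_0+2$.

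Partition the vertices of $\Gamma'/G_1$ into connected \emph{blocks}, as follows. A connected component with fewer than $2K_0$ vertices is one block. The other components are cut, using spanning trees, into blocks with between $2K_0$ and $C(K_0)$ vertices. A \emph{piece} is a connected component of the subgraph of $\Gamma'$ spanned by the preimage of a block. It is \emph{thin} if at most two $G_1$-orbits of moved edges leave its block, and \emph{thick} otherwise.

We claim that a thin piece contains a cycle or a vertex of positive genus. Suppose that it is a tree with $n$ vertices, all rational. At most one of them is fixed by $G_1$, since the path between two fixed vertices would be fixed. That vertex has at least two moved half-edges, and the others have at least three. So at least $n+1$ moved edges leave the piece. In particular its block is not a whole connected component, and therefore $n\ge2K_0$. But at most $2K_0$ moved edges leave a thin piece. This proves the claim.

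Represent each thin piece by one of its vertices, and apply Lemma \ref{lem:tour} with $K_1$. This selects at most $2g/K_1+1$ thin pieces. Let $G_2\subset G_1$ be the subgroup which fixes all their components pointwise. For large $K_1$, the cost is at most $\epsilon g+o(g)$. We now replace $E$ by $L^{G_2}$.

\emph{Step 3: a counting inequality.} Take $\Sigma$ from Lemma \ref{lem:sigma}, and let $Z\subset\Gamma$ be its preimage. We subdivide $\Gamma$ at $Z$. The orbits of $G_2$ on vertices and edges still have at most $K_0$ elements, and $|Z|\le2gK_0$. Each selected piece embeds in $\Gamma/G_2$, and so contains a point of $Z$ by the claim.

We show that every $G_2$-stable set $U$ of vertices of the subdivided graph satisfies
\begin{equation}\label{eq:count}
\#\{\text{moved vertices in }U\}\le C(K_0,K_1)\,b,\qquad b:=|\partial U|+|U\cap Z|.
\end{equation}
Call a piece \emph{clean} if its vertices, and all vertices on the closed moved edges incident to it, lie in $U\setminus Z$. At most $C(K_0)b$ pieces meet $U$ without being clean. Selected pieces are not clean. So by Lemma \ref{lem:tour}, there are at most $C(K_0,K_1)b$ clean thin pieces.

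Consider the images in $\Gamma/G_2$ of the clean thick pieces. Contract each of them to a vertex, and join these vertices by the images of moved edges. The result is a forest, because every loop meets $\Sigma$. Each of its vertices has at least three outgoing moved edges. Hence the number of edges which leave the forest is at least its number of vertices. These edges end on pieces which meet $U$ and are thin or not clean. Since pieces have bounded size and degree, \eqref{eq:count} follows.

\emph{Step 4: generic points on a Frobenius twist.} Let $Z'=\{x\in Z\mid d(x)\le T\}$. By Lemma \ref{lem:sigma}, we have $|Z\setminus Z'|\le2gK_0p^{-T}$. By Lemma \ref{lem:delta}, we have $\delta(x)\le2TA$ on $Z'$.

Apply Lemma \ref{lem:tour} to $Z'$ with $K_2$, and let $x_1,\dots,x_n$ be the selected points. We choose $K_2$ so large, in terms of $T$, that $2TAn\le\epsilon g+o(g)$. Lemma \ref{lem:delta} gives $\sum_{j<J}\iota_j(x_i)\le\delta(x_i)$. So there is $j<J$ with
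\[
\sum_i\iota_j(x_i)\le2TAn/J.
\]
We apply Lemma \ref{lem:points} to $X^{(j)}$ and these points, and write $f=f_N$. Since $\delta_j\le\delta$, the cost of passing to $L^+/E^+$ is at most $\epsilon g+o(g)$.

If $f(x_i)>\epsilon$ and $M$ is large, then $z_i(\iota_j(x_i)+\varpi)>\epsilon/2$. The Cauchy--Schwarz inequality gives
\[
\#\{i\mid f(x_i)>\epsilon\}\le\Bigl(\frac{16g}\epsilon\sum_i(\iota_j(x_i)+\varpi)\Bigr)^{1/2}\le\frac{Cg}{\sqrt J}+o(g).
\]

\emph{Step 5: conclusion.} We have $0\le f\le A$, and the total length of the graph of $X^{(j)}$ is at most $p^Jg/M$. By Lemma \ref{lem:energy} and the Cauchy--Schwarz inequality,
\[
\sum_e|df(e)|\le(8Ag)^{1/2}(p^Jg/M)^{1/2}=o(g).
\]
Hence, for some $y\in[\epsilon,2\epsilon]$, the set $U_0=\{f>y\}$ has $|\partial U_0|=o(g)$. From Step 4 and Lemma \ref{lem:tour},
\[
|U_0\cap Z|\le2gK_0p^{-T}+CK_2g/\sqrt J+o(g).
\]
We apply \eqref{eq:count} to $U=G_2U_0$, for which $b\le K_0(|\partial U_0|+|U_0\cap Z|)$. Choosing $T$ large, and later $J$ large, we find that $U_0$ has at most $\epsilon g/(K_0A)+o(g)$ moved vertices.

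Let $S$ be the set of vertices with $\fc_v>36\epsilon$, computed over $E^+$. They are moved, and they lie in $U_0$ by Proposition \ref{prop:rigid}. Thus $\chi(S)\le\epsilon g/A+o(g)$. Let $E'$ be the compositum of the fixed fields of the pointwise stabilizers of the vertices outside $S$. Then $\fc(E'/E^+)\le36\epsilon$, and $\Gal(L^+/E')$ acts faithfully on $S$. By \eqref{eq:order} and Lemma \ref{lem:cond},
\[
\fd(L^+/E^+)\le C\epsilon g+CA\chi(S)\le C\epsilon g+o(g).
\]
Adding the costs of Steps 1, 2 and 4 completes the proof.
\end{proof}

\section{Pluricanonical forms on the moduli space}

In this section, we prove the theorems stated in the Introduction. Recall that $\cM_g$ is smooth over $k$, and has trivial generic stabilizer for $g\ge3$ \cite{Poo}. At a stable curve, its cotangent space is $H^0(\Omega^1\otimes\omega)$, and its logarithmic cotangent space is $H^0(\omega^2)$. Its canonical class is $13\lambda-2\Delta$, already over $\mathbb Z$ \cite{Mum,HM}.

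\begin{thm}\label{thm:extension}
There is an integer $M=M(p)$ with the following property. Let $g\ge M$, and let $m$ and $\theta_0$ be as in Proposition \ref{prop:theta}. Then every $2m$-canonical form $\theta$ on $\cM_g$ with $\operatorname{div}\theta\ge\operatorname{div}\theta_0+2mM\Delta$ is everywhere regular.
\end{thm}

\begin{proof}
Fix a divisorial valuation of $k(M_g)$. Let $K$ be the associated divisorial field, with $\varpi_K=1$, and let $X/K$ be the generic curve. The strict henselization of $\cM_g$ over the center of the valuation has the form $[\mathcal V/H]$, where $H$ is the automorphism group of the corresponding stable curve. Pulling back $\mathcal V\to\mathcal V/H$ to $K$ and choosing a component, we get a Galois extension $L/K$ with group contained in $H$. It satisfies Assumption \ref{assu}.

Put $\fd=\fd(L/K)$. Let $\Lambda$ be the pullback of the cotangent bundle of $\cM_g$ to $O_L$. The Kodaira--Spencer isomorphism identifies $H^0(X,\omega^2)$ with $\Omega_{K/k}$. It gives inclusions of $O_L$-lattices
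\[
H^0(\cX,\omega^2)\supset\Lambda\subset\Omega_L\supset\Omega_K\otimes O_L.
\]
Their determinants have values $\sum w_e$, some number $j\ge0$, and $\fd$, respectively. The order of $\theta$ along our divisor is $\val\theta+2m(j-\fd)$, where $\val\theta$ is computed in a local generator on the stack.

Suppose that this order is negative. With the weights $\beta$ of Proposition \ref{prop:theta}, we get
\[
j+\tfrac12\sum\beta_ew_e+M\sum w_e<\fd.
\]
So $L\ne K$. Assumption \ref{assu:B} holds with $B=3\fd$ and the lattice $\Omega_K$. Also $\sum w_e\le B/M$.

Let $E=K(t^{1/n})$, where $n$ is prime to $p$, divisible by the prime-to-$p$ part of $[L:K]$, and at least $g^3/B$. Then $\Gal(LE/E)$ is a $p$-group and $\fd(E/K)<1$. Choose $A=A(p)$ so that Corollary \ref{cor:large} gives a field $E'$ with $\fd(E'/E)\le B/12$. For $M$ large in terms of $p$, Proposition \ref{prop:small} gives $\fd(LE/E')\le B/12$. Hence
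\[
\fd\le\fd(LE/K)\le1+B/6=1+\fd/2.
\]
Thus $\fd\le2$ and $B\le6$.

We return to $L/K$ itself. Its conductor $\fc$ is at least $\varpi_K=1$, so $\rho=g\fc/B\ge g/6$. Proposition \ref{prop:scale} gives
\[
1\le\chi(S)\fc\le C/(\log(g/6))^2.
\]
This is false for large $g$.
\end{proof}

We use the following consequence of the theorem of Bakker and Grushevsky \cite{BG} that the effective slope of $\cM_g$ over $\mathbb C$ tends to zero. For every integer $M$ and all sufficiently large $g$, a positive multiple of $\lambda-M\Delta$ is effective.

\begin{thm}\label{thm:main}
For every prime $p$ and all sufficiently large $g$, the space $M_g$ is of general type over $k$.
\end{thm}

\begin{proof}
Let $M$ be as in Theorem \ref{thm:extension}, and let $g$ be large. Sections over $\mathbb Z_{(p)}$ specialize to $k$. So over $k$, a multiple of $\lambda-(M+1)\Delta$ is effective, and $\kappa$ is big. We may replace $\theta_0$ by a power. Thus we may assume that $2m(\lambda-(M+1)\Delta)$ has a nonzero section $\theta_1$, and that the sections of $m\kappa$ define a birational map on $M_g$.

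Let $s_\Delta$ be the section defining $\Delta$. We have
\[
2m(13\lambda-2\Delta)=m\kappa+2m(\lambda-(M+1)\Delta)+2mM\Delta+m\kappa.
\]
Hence $\theta_0\,\theta_1\,s_\Delta^{2mM}\cdot H^0(\cM_g,m\kappa)$ is a space of $2m$-canonical forms which defines a birational map. By Theorem \ref{thm:extension}, all of them are everywhere regular.
\end{proof}

\appendix
\section{General results on curves and graphs}

This appendix contains three lemmas used above. In the first two, $Z$ is a connected projective curve of arithmetic genus $g\ge7$ over an algebraically closed field. It has only nodes and ordinary cusps, and $\omega=\omega_Z$ is ample. We fix a subspace $W\subset H^0(Z,\omega^2)$ of codimension $c$.

Let $Y$ be the union of the components on which $W$ vanishes. Let $Z'$ be the union of the others, and put $T=Y\cap Z'$. The line bundle $\cL=\omega^2|_{Z'}(-T)$ is isomorphic to $\omega_{Z'}\otimes\omega$, so $H^1(\cL)=0$.

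\begin{lem}\label{lem:subcurve}
We have $\deg\omega|_Y\le c$ and $|T|\le2c$.
\end{lem}

\begin{proof}
Since $H^1(\cL)=0$, the restriction of bicanonical sections to $Y$ is surjective. By Riemann--Roch, $c\ge h^0(Y,\omega^2)\ge(3\deg\omega|_Y+|T|)/2$.
\end{proof}

The next proof combines Castelnuovo's argument with the duality method of \cite{CFHR}.

\begin{lem}\label{lem:mult}
Suppose that no connected subcurve of $Z$ of arithmetic genus one meets the rest in a single node. Then $W^2$ has codimension at most $Cc$ in $H^0(Z,\omega^4)$, for an absolute constant $C$. In particular, $H^0(\omega^2)^2=H^0(\omega^4)$.
\end{lem}

\begin{proof}
The case $W=0$ is clear. We have $W\subset H^0(Z',\cL)$. By Lemma \ref{lem:subcurve}, the subspace $H^0(Z',\cL^2)$ has codimension at most $Cc$ in $H^0(Z,\omega^4)$. Choose $s\in W$ which is nonzero on every component of $Z'$, and let $D\subset Z'$ be its divisor as a section of $\cL$.

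Consider the linear forms on $H^0(\cL^2)$ which vanish on $W^2$. Those which also vanish on $sH^0(\cL)$ form a subspace $\mathcal A$ of codimension at most $c$. We regard $\mathcal A$ as a space of linear forms on $H^0(D,\cL^2)$. For $\alpha\in\mathcal A$, let $\Xi\subset D$ be the smallest subscheme through which $\alpha$ factors. We write $|\Xi|$ for its length.

The pairing $\alpha(ab)$ on $\cL|_\Xi$ is nondegenerate, and the image of $W$ is totally isotropic. This image has dimension at least $|\Xi|-h^1(\cL I_\Xi)-c$. Therefore
\begin{equation}\label{eq:isotropic}
|\Xi|\le2h^1(\cL I_\Xi)+2c.
\end{equation}

By duality, $h^1(\cL I_\Xi)=\dim\operatorname{Hom}(\cL I_\Xi,\omega_{Z'})$. Let $Y_i$ be the connected components of the union of the components on which a general such homomorphism is nonzero. Let $\mathcal G_i$ be the image of $\cL I_\Xi$ in $\cL|_{Y_i}$. Every homomorphism factors through $\bigoplus\mathcal G_i\to\bigoplus\omega_{Y_i}$. So $h^1(\cL I_\Xi)=\sum a_i$, where $a_i=h^1(\mathcal G_i)\ge1$.

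Let $p_i$ be the arithmetic genus of $Y_i$, and let $k_i$ be the number of nodes joining it to the rest of $Z$. Put $l_i=|\Xi\cap Y_i|+|T\cap Y_i|$, so that $\sum l_i\le|\Xi|+|T|$. We have injections with cokernels of finite length
\[
\cO_{Y_i}\xrightarrow{\ s\ }\mathcal G_i\longrightarrow\omega_{Y_i}.
\]
The second cokernel has length $l_i-(2p_i-2+2k_i)\ge0$. Hence
\[
a_i\le p_i,\qquad a_i\le l_i-2p_i+3-2k_i,\qquad\text{and so}\qquad3a_i\le l_i+3-2k_i.
\]
If $k_i=0$, then $l_i\ge2g-2\ge12$. If $k_i=1$, then $p_i\ge2$ by hypothesis, and $l_i\ge4$. In these cases, and trivially if $k_i\ge2$, we get $a_i\le5l_i/12$. Now \eqref{eq:isotropic} gives $|\Xi|\le5|T|+12c\le22c$.

The scheme $D$ is Gorenstein. So the $\cO_D$-module generated by $\mathcal A$ is isomorphic to an ideal of $\cO_D$. The local rings of $Z'$ have multiplicity at most two, so their ideals are generated by two elements. Hence two general elements of $\mathcal A$ generate this module. Each of them generates a submodule of length at most $22c$. Thus $\dim\mathcal A\le44c$.
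\end{proof}

\begin{lem}\label{lem:tour}
Let $Z$ be a set of vertices of a finite connected graph, and let $K\ge1$ be an integer. There is a subset $Z_0\subset Z$ with $|Z_0|\le|Z|/K+1$ such that every set $U$ of vertices satisfies
\[
|Z\cap U|\le K\bigl(|Z_0\cap U|+2|\partial U|\bigr).
\]
\end{lem}

\begin{proof}
Take a walk which traverses every edge twice, and list $Z$ in the order of first visit. Cut the list into runs of $K$ elements, the last one possibly shorter. Let $Z_0$ consist of the first elements of the runs. If a run meets $U$, then either its first element lies in $U$, or the walk crosses $\partial U$ during that run.
\end{proof}

\begin{thebibliography}{CFHR99}

\bibitem[AS02]{AS} A.~Abbes and T.~Saito. Ramification of local fields with imperfect residue fields. \emph{Amer. J. Math.} 124 (2002).

\bibitem[Ax70]{Ax} J.~Ax. Zeros of polynomials over local fields---the Galois action. \emph{J. Algebra} 15 (1970).

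\bibitem[BG26]{BG} B.~Bakker and S.~Grushevsky. The asymptotic slopes of $\overline M_g$ and $\overline A_g$. arXiv:2612.02343.

\bibitem[Bor04]{Bor} J.~Borger. Conductors and the moduli of residual perfection. \emph{Math. Ann.} 329 (2004).

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud. \emph{N\'eron models}. Springer, 1990.

\bibitem[CFHR99]{CFHR} F.~Catanese, M.~Franciosi, K.~Hulek and M.~Reid. Embeddings of curves and surfaces. \emph{Nagoya Math. J.} 154 (1999).

\bibitem[CTT16]{CTT} A.~Cohen, M.~Temkin and D.~Trushin. Morphisms of Berkovich curves and the different function. \emph{Adv. Math.} 303 (2016).

\bibitem[EH87]{EH} D.~Eisenbud and J.~Harris. The Kodaira dimension of the moduli space of curves of genus $\ge23$. \emph{Invent. Math.} 90 (1987).

\bibitem[FJP20]{FJP} G.~Farkas, D.~Jensen and S.~Payne. The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$. arXiv:2005.00622.

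\bibitem[Fon85]{Fon} J.-M.~Fontaine. Il n'y a pas de vari\'et\'e ab\'elienne sur $\mathbb Z$. \emph{Invent. Math.} 81 (1985).

\bibitem[HM82]{HM} J.~Harris and D.~Mumford. On the Kodaira dimension of the moduli space of curves. \emph{Invent. Math.} 67 (1982).

\bibitem[Lip69]{Lip} J.~Lipman. Rational singularities, with applications to algebraic surfaces and unique factorization. \emph{Publ. Math. IH\'ES} 36 (1969).

\bibitem[Mir07]{Mir07} M.~Mirzakhani. Weil--Petersson volumes and intersection theory on the moduli space of curves. \emph{J. Amer. Math. Soc.} 20 (2007).

\bibitem[Mir13]{Mir13} M.~Mirzakhani. Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus. \emph{J. Differential Geom.} 94 (2013).

\bibitem[MZ15]{MZ} M.~Mirzakhani and P.~Zograf. Towards large genus asymptotics of intersection numbers on moduli spaces of curves. \emph{Geom. Funct. Anal.} 25 (2015).

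\bibitem[Mor01]{Mor} A.~Moriwaki. The $\mathbb Q$-Picard group of the moduli space of curves in positive characteristic. \emph{Internat. J. Math.} 12 (2001).

\bibitem[Mum77]{Mum} D.~Mumford. Stability of projective varieties. \emph{Enseign. Math.} 23 (1977).

\bibitem[Poo00]{Poo} B.~Poonen. Varieties without extra automorphisms I: curves. \emph{Math. Res. Lett.} 7 (2000).

\bibitem[Saw19]{Saw} W.~Sawin. $\overline M_{1,n}$ is usually not uniruled in characteristic $p$. \emph{\'Epijournal G\'eom. Alg\'ebrique} 3 (2019).

\bibitem[Sch91]{Sch} D.~Schubert. A new compactification of the moduli space of curves. \emph{Compositio Math.} 78 (1991).

\bibitem[Ser79]{Ser} J.-P.~Serre. \emph{Local fields}. Springer, 1979.

\bibitem[Sti73]{Sti} H.~Stichtenoth. \"Uber die Automorphismengruppe eines algebraischen Funktionenk\"orpers von Primzahlcharakteristik I. \emph{Arch. Math.} 24 (1973).

\bibitem[Tai82]{Tai} Y.-S.~Tai. On the Kodaira dimension of the moduli space of abelian varieties. \emph{Invent. Math.} 68 (1982).

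\bibitem[Wae25]{Wae} A.~Waeterschoot. The different for base change of arithmetic curves. arXiv:2504.16543.

\bibitem[Yas24]{Yas} T.~Yasuda. Motivic integration over wild Deligne--Mumford stacks. \emph{Algebr. Geom.} 11 (2024).

\end{thebibliography}
\end{document}
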